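\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\varphi}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}
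\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\wtow}{weak$^*$-to-weak$^*$ }

\begin{document}
\title[Model spaces and Lipschitz functions]{The dimension of a model space\\and its Lipschitz-free space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lipschitz-free space, hyperbolic space, horosphere, isomorphic classification, Banach--Mazur distance, spaces of smooth functions}
\subjclass[2020]{46B03, 51M10 (primary), and 46B20, 46B80, 46E15 (secondary)}

\begin{abstract}
We classify the Lipschitz-free spaces over the hyperbolic spaces, the Euclidean spaces and the spheres: two of them are isomorphic if and only if the dimensions agree. A tiling of $\mathbb{H}^d$ by horospherical slabs shows that the Banach--Mazur distance between $\mathcal{F}(\mathbb{H}^d)$ and $\mathcal{F}(\mathbb{R}^d)$ is bounded independently of $d$, and that the isomorphism persists in infinite dimension. Conversely, for $m>d$ the space $\mathcal{F}(\mathbb{H}^m)$ does not embed into the free space over any complete Riemannian $d$-manifold. In particular, $\mathcal{F}(\mathbb{R}^2)$ and $\mathcal{F}(\mathbb{R}^3)$ are not isomorphic, which solves a well-known problem. The same argument distinguishes the spaces $C^1([0,1]^d)$ for different $d$.
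\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a metric space with a base point $0_M$. The real Lipschitz functions on $M$ that vanish at $0_M$, normed by their Lipschitz constant, form the Banach space $\Lip_0(M)$. The point evaluations span a predual of this space, the Lipschitz-free space $\F(M)$. It contains an isometric copy of $M$, and every Lipschitz map from $M$ into a Banach space that vanishes at $0_M$ extends to a bounded linear operator on $\F(M)$. We refer to \cite{GK, Weaver} for the general theory. A basic question is how much of the geometry of $M$ can be read off from the isomorphism class of $\F(M)$.

The first spaces on which to test this question are the model spaces $\Sph^d$, $\R^d$ and $\H^d$. Here it is known that curvature cannot be read off. The isomorphism $\F(\Sph^d)\simeq\F(\R^d)$ is proved in \cite[Theorem~4.21]{AACD}, and M.~Doucha and P.~Kaufmann asked about the hyperbolic case in \cite{DK}. Using tilings by right-angled polytopes, C.~Bargetz, F.~Luggin and T.~Russo \cite{BLR} obtained
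\begin{equation}\label{eq:BLR}
\F(\H^d)\simeq\F(\R^d)\oplus\F(\mathcal N)\qquad(d=2,3,4),
\end{equation}
where $\mathcal N$ is a net in $\H^d$. C.~Gartland \cite{Gartland} then showed, by means of stochastic embeddings into trees, that $\F(\mathcal N)\simeq\ell_1$ and $\F(\H^d)\simeq\F(\R^d)$ for every finite $d$. His proof depends on the finiteness of the Nagata dimension and does not provide a bound uniform in $d$.

Whether the dimension can be read off has remained open. A.~Naor and G.~Schechtman \cite{NS}, following a method of S.V.~Kislyakov \cite{Kislyakov}, proved that $\F(\R^2)$ does not embed into $\F(\R)=L_1$. Recently T.~Kania and J.~K\k{a}kol \cite{KK} showed that it does not embed into $\F(\R\times\Z^k)$ either. These results separate dimension one from all the others, but no two of the spaces $\F(\R^d)$ with $d\geq2$ were known to be non-isomorphic; see \cite[Problem~1]{Mason} for a recent statement of the problem.

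In this paper we complete the classification. Our main result, Theorem~\ref{thm:main}, states that for any two model spaces $M$ and $N$, of finite or infinite dimension,
\[
\F(M)\simeq\F(N)\qquad\Longleftrightarrow\qquad\dim M=\dim N.
\]
Both implications hold in a strong form. If the dimensions agree, the Banach--Mazur distance is at most a universal constant; in particular,
\[
\sup_{d}\, d_{BM}\big(\F(\H^d),\F(\R^d)\big)<\infty\qquad\text{and}\qquad\F(\H^\infty)\simeq\F(\ell_2),
\]
where $\H^\infty$ is the separable infinite-dimensional hyperbolic space. If $\dim M>\dim N$, there is not even a bi-Lipschitz embedding of $\F(M)$ into $\F(N)$. This second half needs no assumption on the curvature: for every complete connected Riemannian manifold $N$ of finite dimension,
\[
\F(\H^m)\ \text{embeds into}\ \F(N)\qquad\Longleftrightarrow\qquad m\leq\dim N.
\]
We also show that no other choice of the uniformly discrete space $\mathcal N$ allows one to change the dimension of the Euclidean summand in \eqref{eq:BLR}, and that the spaces $C^1([0,1]^d)$ are mutually non-isomorphic. For the duals $\Lip_0(M)$ we obtain the classification up to \wtow continuous isomorphisms only (Remark~\ref{rem:duals}).

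To construct the isomorphism we keep the plan of \cite{BLR}, which is to cut a Lipschitz function into functions on tiles that vanish on part of the boundary. Our tiles, however, are the slabs between concentric horospheres. They exist in every dimension, and the exponential contraction from one horosphere to the next removes the need for a net. Both the decomposition and its inverse are given by one-line formulas.

For the converse we represent elements of free spaces by vector fields, as in \cite{CKK, GL}. An operator from $\F(\R^m)$ to $\F(\R^d)$ then assigns to each function $g\in L_1(\R^m)$ a system of $m$ vector fields on $\R^d$, one for each of the fields $ge_1,\dots,ge_m$. We restrict $g$ to a set on which this assignment almost attains its norm. There, uniform convexity forces all the systems to be almost proportional to one fixed smooth system. If $m>d$, the latter satisfies a linear relation at every point. A plane wave $g$ of high frequency supplies $m-1$ further relations, and together they force the image of the wave to be small. Working where a map is almost maximally stretched is a familiar device, used for instance in \cite{BK}. We also use the fact that multiplication by a smooth function commutes with the gradient up to a compact error, which underlies J.~Bourgain's work \cite{Bourgain} on the Dunford--Pettis property.

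The paper is organised as follows. Section~\ref{sec:prelim} collects the tools we need, and Section~\ref{sec:hyperbolic} describes the hyperbolic space and its tiling. The Euclidean problem on a single slab is treated in Section~\ref{sec:slab}. Section~\ref{sec:main} contains the two halves of the proof and the consequences. The non-embedding argument, in Sections~\ref{ssec:waves} and~\ref{ssec:obstruction}, can be read directly after Section~\ref{sec:prelim}.

\section{Preliminary material}\label{sec:prelim}
All Banach spaces are real. If $K\subset M$, then $\F(K)$ is isometric to a subspace of $\F(M)$, and bi-Lipschitz equivalent spaces have isomorphic free spaces. On bounded subsets of $\Lip_0(M)$ the weak$^*$ topology is that of pointwise convergence. Hence a pointwise closed subspace $X$ of $\Lip_0(M)$ is a dual space, and so is the $\ell_\infty$-sum $\ell_\infty(X)$ of countably many copies of $X$. A bounded operator between such spaces is \wtow continuous as soon as it is continuous for pointwise convergence; see \cite{Weaver}. This applies whenever each value of the output is a fixed finite linear combination of values of the input, and we use it without further mention.

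We need two elementary estimates. First,
\begin{equation}\label{eq:product}
\Lip(\p f)\leq\|\p\|_\infty\Lip(f)+\Lip(\p)\sup\{|f(x)|\colon\p(x)\neq0\}.
\end{equation}
Second, if at each point at most $n$ of the functions $f_k$ are nonzero, then
\begin{equation}\label{eq:overlap}
\Lip\Big(\sum_kf_k\Big)\leq2n\sup_k\Lip(f_k).
\end{equation}

For dual spaces $X$ and $Y$ we write $X\lhd Y$ if there are \wtow continuous operators $I\colon X\to Y$ and $R\colon Y\to X$ with $RI=\mathrm{Id}$ and $\|I\|\|R\|$ bounded by a universal constant. We write $X\approx Y$ if there is a \wtow continuous isomorphism with universally bounded distortion. `Universal' means, in particular, independent of the dimension. The Pe{\l}czy\'nski decomposition method, applied to the preduals, gives
\begin{equation}\label{eq:Pelczynski}
\ell_\infty(Y)\lhd X\lhd\ell_\infty(Y)\qquad\Longrightarrow\qquad X\approx\ell_\infty(Y).
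\end{equation}

A Banach space has the \emph{Schur property} if its weakly null sequences are norm null. Free spaces over uniformly discrete metric spaces have this property \cite[Proposition~4.4]{Kalton}. To pass from linear to bi-Lipschitz embeddings we use a theorem of S.~Heinrich and P.~Mankiewicz \cite{HM} (see also \cite[Chapter~7]{BL}): a separable Banach space that admits a bi-Lipschitz embedding into a dual Banach space is linearly isomorphic to a subspace of that space.
\smallskip

By a \emph{manifold} we always mean a complete connected Riemannian manifold of finite dimension and without boundary. It will be convenient to replace its free space by a larger space that is normed by smooth functions.

\begin{definition}
For a manifold $N$, let $\D(N)$ be the space of linear functionals $\mu$ on $C_c^\infty(N)$ such that
\[
\|\mu\|:=\sup\{\langle\mu,G\rangle\colon G\in C_c^\infty(N),\ \|\nabla G\|_\infty\leq1\}<\infty.
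\]
Thus $\D(N)$ is the dual of the space $\{\nabla G\colon G\in C_c^\infty(N)\}$ with the supremum norm.
\end{definition}

\begin{lemma}\label{lem:F-in-D}
The map that sends $\mu\in\F(N)$ to the functional $G\mapsto\langle\mu,G-G(0_N)\rangle$ is an isometric embedding of $\F(N)$ into $\D(N)$.
\end{lemma}

\begin{proof}
The map has norm at most one. Let $\mu$ be a finite combination of point evaluations and let $f\in\Lip_0(N)$ be $1$-Lipschitz with $\langle\mu,f\rangle=\|\mu\|$. Truncating $f$ between the functions $\pm\max\{r-\dist(\cdot,0_N),0\}$, with $r$ large, we may assume that its support is bounded, hence compact. By \cite{AFLR}, every $1$-Lipschitz function $f$ on $N$ is a uniform limit of smooth functions $f_n$ with $\limsup\Lip(f_n)\leq1$. Take $\chi\in C_c^\infty(N)$ with $0\leq\chi\leq1$ and $\chi=1$ near $\supp f$. Then $\chi f_n\to f$ uniformly and $\limsup\|\nabla(\chi f_n)\|_\infty\leq1$, so the image of $\mu$ has norm at least $\|\mu\|$.
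\end{proof}

Finally, we use measures with values in the Euclidean vector bundles $TN$ and $(TN)^m=TN\oplus\dots\oplus TN$. Such a measure has the form $V=a\,|V|$, where $|V|$ is a finite positive Borel measure on $N$ and $a$ is a Borel section of length one. With the norm $\|V\|=|V|(N)$, these measures form the dual of the space of continuous sections vanishing at infinity (the Riesz representation theorem). A $TN$-valued measure $v$ defines an element $[v]\in\D(N)$ by
\[
\langle[v],G\rangle:=\int_N\nabla G\cdot dv,
\]
and $\|[v]\|\leq\|v\|$.

\section{Hyperbolic geometry}\label{sec:hyperbolic}
For a nonzero cardinal $d$, let $\E^d$ be the Hilbert space of dimension $d$, so that $\E^d=\R^d$ for finite $d$. Let $\Sph^d$ be the unit sphere of $\E^d\oplus\R$ with the angular metric. Write $\E^d=H\oplus\R$. The \emph{hyperbolic space} $\H^d$ is the set $H\times\R$ with the line element
\[
e^{-2t}|dx|^2+dt^2\qquad(x\in H,\ t\in\R),
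\]
the distance being the infimum of the lengths of piecewise $C^1$ curves. The substitution $y=e^t$ turns this into the usual upper half-space model; for infinite $d$ see \cite[Chapter~2]{DSU}. Our base point is $(0,0)$. We call $\Sph^d$, $\E^d$ and $\H^d$ the \emph{model spaces} of dimension $d$.

In these coordinates the Lipschitz condition can be checked one variable at a time.

\begin{lemma}\label{lem:criterion}
For $f\colon\H^d\to\R$ consider the inequalities
\[
|f(x,t)-f(x',t)|\leq ae^{-t}|x-x'|,\qquad|f(x,t)-f(x,t')|\leq b|t-t'|,
\]
where $x,x'\in H$ and $t,t'\in\R$. If $f$ is Lipschitz, they hold with $a=b=\Lip(f)$. Conversely, if they hold, then $\Lip(f)\leq\sqrt{a^2+b^2}$.
\end{lemma}

\begin{proof}
Horizontal and vertical segments have lengths $e^{-t}|x-x'|$ and $|t-t'|$, which gives the first claim. For the second, let $\gamma(s)=(x(s),t(s))$ be a piecewise $C^1$ curve. Then $f\circ\gamma$ is Lipschitz and almost everywhere
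\[
|(f\circ\gamma)'|\leq ae^{-t}|\dot x|+b|\dot t|\leq\sqrt{a^2+b^2}\,\sqrt{e^{-2t}|\dot x|^2+\dot t^2}.
\]
Integrating and taking the infimum over $\gamma$ finishes the proof.
\end{proof}

\subsection{A tiling by slabs}
The sets $H\times\{t\}$ are horospheres with a common centre at infinity. Those of integer height cut $\H^d$ into the \emph{slabs}
\[
P_k:=H\times[k,k+1]\qquad(k\in\Z).
\]
The map $(x,t)\mapsto(e^kx,k+t)$ is an isometry of $\H^d$ that carries $P_0$ onto $P_k$. We use it to parametrise every tile by the single set $P:=H\times[0,1]$, which from now on carries the Euclidean metric of $\E^d$.

\section{Lipschitz functions on slabs}\label{sec:slab}
In this section we identify the space of functions that will appear on each tile. The ideas are known: the decomposition into annuli is due to N.J.~Kalton \cite{Kalton}, and P.~Kaufmann \cite{Kaufmann} combined it with the Pe{\l}czy\'nski method to compare a Banach space with its ball. For the sphere see \cite{AACD}. We give the details because we need the constants to be universal.

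\begin{definition}
Let $Z$ be the space of Lipschitz functions on $P$ that vanish on the upper face $H\times\{1\}$. Let $W$ be the space of Lipschitz functions on $\E^d$ that vanish outside the open unit ball $B$. Both are normed by the Lipschitz constant.
\end{definition}

For $g\in Z$ we denote by $\bar g$ the extension of $g$ to $H\times\R$ given by $\bar g(x,t)=0$ for $t\geq1$ and $\bar g(x,t)=g(x,0)$ for $t\leq0$. Its Euclidean Lipschitz constant is that of $g$. Note also that replacing $B$ by any other open ball produces an isometric copy of $W$, by translation and scaling.

\begin{lemma}\label{lem:Q}
There is a linear map $Q$ from the Lipschitz functions on $\overline B$ to $W$ that is continuous for pointwise convergence, annihilates the constants, and satisfies $\Lip(Qf)\leq5\Lip(f)$ and $Q(g|_{\overline B})=g$ for $g\in W$.
\end{lemma}

\begin{proof}
Fix a unit vector $x_0$, write $\hat x=x/|x|$ for $x\neq0$, and let $\hat0=x_0$. Put
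\[
Qf(x):=f(x)-|x|f(\hat x)-(1-|x|)f(x_0)\qquad(x\in\overline B).
\]
This function vanishes on the unit sphere, so extending it by zero does not change its Lipschitz constant. Only the estimate requires proof, and for it we may assume that $f(x_0)=0$ and $\Lip(f)=1$. Then $|f|\leq2$, and
\[
\big||x|f(\hat x)-|y|f(\hat y)\big|\leq2\big||x|-|y|\big|+|y|\,|\hat x-\hat y|\leq4|x-y|,
\]
because $|y|(\hat x-\hat y)=(|y|-|x|)\hat x+(x-y)$.
\end{proof}

\begin{proposition}\label{prop:Euclidean}
For every $d$ we have $\ell_\infty(Z)\approx\Lip_0(\E^d)\approx\Lip_0(\Sph^d)$.
\end{proposition}

\begin{proof}
We first prove that
\begin{equation}\label{eq:chain}
\ell_\infty(W)\lhd W\lhd Z\lhd\Lip_0(\E^d)\lhd\ell_\infty(W).
\end{equation}
For the first relation, take a sequence of disjoint open balls in $B$ and place one copy of $W$ on each. Summation is a bounded map $\ell_\infty(W)\to W$ by \eqref{eq:overlap}, and applying a rescaled copy of $Q$ on each ball gives a left inverse. The second relation follows in the same way from one ball inside $P$. For the third, the map $g\mapsto\bar g-\bar g(0,0)$ has the left inverse that sends $f$ to the function $(x,t)\mapsto f(x,t)-f(x,1)$ on $P$.

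For the last relation, let $\p(s)=\cos(\pi s/2)$ for $|s|\leq1$ and $\p(s)=0$ otherwise. For $k\in\Z$ put $\p_k(x)=\p(\log_2|x|-k)$ and $\p_k(0)=0$. Then $\Lip(\p_k)\leq5\cdot2^{-k}$, the function $\p_k$ vanishes outside $2^{k+1}B$, at most two of the $\p_k$ are nonzero at each point, and $\sum_k\p_k^2=1$ away from the origin. Place the $k$-th copy of $W$ on the ball $2^{k+1}B$ and set
\[
If:=(\p_kf)_{k\in\Z},\qquad R\big((g_k)_{k\in\Z}\big):=\sum_{k\in\Z}\p_kg_k.
\]
On $2^{k+1}B$ we have $|f|\leq2^{k+1}\Lip(f)$ and $|g_k|\leq2^{k+1}\Lip(g_k)$. Hence \eqref{eq:product} and \eqref{eq:overlap} give $\|I\|\leq11$ and $\|R\|\leq44$. Since $RI=\mathrm{Id}$, this proves \eqref{eq:chain}. By \eqref{eq:Pelczynski} we obtain $Z\approx\Lip_0(\E^d)\approx\ell_\infty(W)$, and therefore also $\ell_\infty(Z)\approx\ell_\infty(W)$.

For the sphere, consider the caps $C_\pm=\{(x,s)\in\Sph^d\colon\pm s\geq-1/2\}$. The stereographic projections $(x,s)\mapsto x/(\sqrt3(1\pm s))$ map them onto $\overline B$ with universal bi-Lipschitz constants. They identify $W$ with the spaces $W_\pm$ of Lipschitz functions on $\Sph^d$ that vanish outside the interior of $C_\pm$. The map $W_+\to\Lip_0(\Sph^d)$ that subtracts the value at the base point has a left inverse by Lemma~\ref{lem:Q}, so $W\lhd\Lip_0(\Sph^d)$. Next, let $\psi(x,s)=\min\{1,\max\{0,s+1/2\}\}$. By \eqref{eq:product}, the map $f\mapsto(\psi f,(1-\psi)f)$ from $\Lip_0(\Sph^d)$ to $W_+\oplus_\infty W_-$ has norm at most $1+\pi$. Adding the two components and subtracting the value at the base point is a left inverse. Thus $\ell_\infty(W)\lhd\Lip_0(\Sph^d)\lhd\ell_\infty(W)$, and \eqref{eq:Pelczynski} applies again.
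\end{proof}

\section{Operators on free spaces and proof of the main result}\label{sec:main}
In Section~\ref{ssec:decomposition} we identify $\Lip_0(\H^d)$ with $\ell_\infty(Z)$. In Section~\ref{ssec:waves} we prepare two lemmas, one for the domain and one for the range of an operator between free spaces. They are used in Section~\ref{ssec:obstruction} to show that an embedding cannot lower the dimension. Section~\ref{ssec:conclusion} puts the pieces together.

\subsection{Decomposition into functions on slabs}\label{ssec:decomposition}
Here $d$ is any nonzero cardinal and $\ell_\infty(Z)$ is indexed by $\Z$. On each tile we subtract from a function its values on the upper face. That is, we define $\Phi\colon\Lip_0(\H^d)\to\ell_\infty(Z)$ by
\[
(\Phi f)_k(x,t):=f(e^kx,k+t)-f(e^kx,k+1)\qquad((x,t)\in P).
\]

\begin{proposition}\label{prop:Phi}
The operator $\Phi$ is a \wtow continuous isomorphism with $\|\Phi\|\|\Phi^{-1}\|\leq8$. Its inverse sends $g=(g_k)_{k\in\Z}$ to the function
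\[
\Psi g(x,t):=\sum_{k\in\Z}\big(\bar g_k(e^{-k}x,t-k)-\bar g_k(0,-k)\big).
\]
\end{proposition}

\begin{proof}
Let $\Lip(f)\leq1$. By Lemma~\ref{lem:criterion}, $(\Phi f)_k$ is $(1+e^{-1})$-Lipschitz in $x$ and $1$-Lipschitz in $t$, and it vanishes for $t=1$. Hence $\|\Phi\|\leq\sqrt{1+(1+e^{-1})^2}<1.7$. The \wtow continuity is clear from the formula. If $\Phi f=0$, then $f$ is constant on every vertical line, so
\[
|f(x,t)|=|f(x,s)-f(0,s)|\leq e^{-s}|x|\qquad\text{for all }s\in\R.
\]
Letting $s\to\infty$ shows that $\Phi$ is injective.

Now let $\|g\|\leq1$. The $k$-th term of the series for $\Psi g(x,t)$ is zero if $k+1\leq\min\{t,0\}$. If $k\geq\max\{t,0\}$, it equals $g_k(e^{-k}x,0)-g_k(0,0)$ and has modulus at most $e^{-k}|x|$. So the series converges, and $\Psi g(0,0)=0$. At height $t$ only the terms with $k>t-1$ depend on $x$, whence
\[
|\Psi g(x,t)-\Psi g(x',t)|\leq\sum_{k>t-1}e^{-k}|x-x'|\leq\frac{e^2}{e-1}\,e^{-t}|x-x'|.
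\]
On $P_k$ only the $k$-th term depends on $t$. This shows both that $\Psi g$ is $1$-Lipschitz in $t$ and that
\[
(\Phi\Psi g)_k(x,t)=g_k(x,t)-g_k(x,1)=g_k(x,t).
\]
Lemma~\ref{lem:criterion} gives $\|\Psi\|\leq\sqrt{1+e^4/(e-1)^2}<4.5$. As $\Phi$ is injective and $\Phi\Psi=\mathrm{Id}$, we have $\Psi=\Phi^{-1}$.
\end{proof}

\subsection{Plane waves and cut-off functions}\label{ssec:waves}
Let $K\subset\R^m$ be a compact set of positive Lebesgue measure; after a translation we assume that it contains the base point $0$. We write $|A|$ for the measure of $A\subset\R^m$. For $v\in L_1(\R^m;\R^m)$ put
\[
\langle q(v),f\rangle:=\int v\cdot\nabla f\,dx\qquad(f\in\Lip_0(\R^m)).
\]
Then $q(v)\in\F(\R^m)$ and $\|q(v)\|\leq\|v\|_1$; see \cite{CKK, GL}. If $v$ vanishes outside $K$, then $q(v)\in\F(K)$. This follows from the Hahn--Banach theorem, because the gradient of a Lipschitz function that vanishes on $K$ is zero almost everywhere on $K$.

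\begin{lemma}\label{lem:waves}
Let $E\subset K$ have positive measure, let $\xi\in\R^m$ be a unit vector, and put
\[
g_n(x):=|E|^{-1}\one_E(x)\sgn\sin(n\,\xi\cdot x).
\]
\begin{enumerate}[label=\textup{(\roman*)}]
\item The sequence $q(g_n\xi)$ is normalised and weakly null in $\F(K)$.
\item If $\eta\in\R^m$ is orthogonal to $\xi$, then $\|q(g_n\eta)\|\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $s_n(x)=\sgn\sin(n\,\xi\cdot x)$ tend to zero weak$^*$ in $L_\infty(\R^m)$. Hence $(g_n)$ is weakly null in $L_1$, and $(q(g_n\xi))$ is weakly null. The field $s_n\xi$ is the gradient of a $1$-Lipschitz function, on which $q(g_n\xi)$ takes the value $1=\|g_n\|_1$. This proves (i).

For (ii) it suffices, by density in $L_1$, to show that $\|q(\p s_n\eta)\|\to0$ in $\F(\R^m)$ for every $\p\in C_c^\infty(\R^m)$. Since $s_n$ is constant on lines parallel to $\eta$, integration by parts along these lines gives
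\[
\langle q(\p s_n\eta),f\rangle=-\int s_n\,(\eta\cdot\nabla\p)\,f\,dx.
\]
As $f$ runs through the unit ball of $\Lip_0(\R^m)$, the functions $(\eta\cdot\nabla\p)f$ form a relatively compact subset of $L_1$, by the Arzel\`a--Ascoli theorem. On such a set $(s_n)$ tends to zero uniformly.
\end{proof}

\begin{lemma}\label{lem:cutoff}
Let $N$ be a manifold and let $(v_n)$ be a bounded sequence of $TN$-valued measures with $\|[v_n]\|\to0$. If $\chi$ is the sum of a constant and a function in $C_c^\infty(N)$, then the sequence $([\chi v_n])$ is relatively norm compact in $\D(N)$.
\end{lemma}

\begin{proof}
We may assume that $\chi\in C_c^\infty(N)$. Let $G\in C_c^\infty(N)$ with $\|\nabla G\|_\infty\leq1$, and put $G_0=G-G(0_N)$. By the product rule,
\[
\langle[\chi v_n],G\rangle=\langle[v_n],\chi G_0\rangle-\int G_0\,\nabla\chi\cdot dv_n.
\]
The restrictions of the functions $G_0$ to $\supp\chi$ are uniformly bounded and $1$-Lipschitz. So $\|\nabla(\chi G_0)\|_\infty$ is bounded independently of $G$, and the first term tends to zero uniformly in $G$. The scalar measures $\nabla\chi\cdot v_n$ form a bounded sequence in $C(\supp\chi)^*$, so every subsequence has a weak$^*$ convergent subsequence. Along it the second term converges uniformly in $G$, by the Arzel\`a--Ascoli theorem.
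\end{proof}

\subsection{Operators that lower the dimension}\label{ssec:obstruction}
We now come to the central step of the paper.

\begin{proposition}\label{prop:obstruction}
Let $K\subset\R^m$ be a compact set of positive measure, let $N$ be a manifold with $\dim N<m$, and let $U\colon\F(K)\to\D(N)$ be a bounded linear operator. For every $\e>0$ there is a normalised weakly null sequence $(\mu_n)$ in $\F(K)$ with $\limsup_n\|U\mu_n\|\leq\e$.
\end{proposition}

\begin{proof}
We give $(T_pN)^m$ the inner product $a\cdot b=\sum_ia_i\cdot b_i$, and we regard $a\in(T_pN)^m$ as the linear map
\[
\R^m\to T_pN,\qquad\theta\mapsto a\theta:=\sum_{i=1}^m\theta_ia_i.
\]
Note that $|a\theta|\leq|a||\theta|$. For a $(TN)^m$-valued measure $V=a|V|$ we write $V\theta$ for the $TN$-valued measure $(a\theta)|V|$. For $F\in C_c^\infty(N;\R^m)$ we write $\nabla F=(\nabla F_1,\dots,\nabla F_m)$.

With $e_1,\dots,e_m$ the standard basis of $\R^m$, consider the bilinear form
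\[
\Lambda(g,F):=\sum_{i=1}^m\langle Uq(ge_i),F_i\rangle\qquad\big(g\in L_1(K),\ F\in C_c^\infty(N;\R^m)\big).
\]
Let $L\leq m\|U\|$ be the least constant with $|\Lambda(g,F)|\leq L\|g\|_1\|\nabla F\|_\infty$. If $L=0$, any sequence from Lemma~\ref{lem:waves}(i) will do. Otherwise we rescale $U$ so that $L=1$. It is then enough to obtain the bound $4\e$ for each $\e\in(0,1)$.

Say that a $(TN)^m$-valued measure $V$ \emph{represents} $g$ if $\Lambda(g,F)=\int\nabla F\cdot dV$ for all $F$. By the theorems of Hahn--Banach and Riesz, every $g$ is represented by some $V$ with $\|V\|\leq\|g\|_1$. Taking $F=G\theta$ with $G$ scalar, we see that
\begin{equation}\label{eq:represent}
Uq(g\theta)=[V\theta]\qquad\text{whenever $V$ represents $g$ and $\theta\in\R^m$.}
\end{equation}

\emph{Step 1: directions in general position.}
Fix an integer $J\geq m/\e$ and unit vectors $\xi_1,\dots,\xi_J\in\R^m$, any $m$ of which are linearly independent. For each set $S$ of $m$ indices, the function $\theta\mapsto\max_{j\in S}|\theta\cdot\xi_j|$ has a positive minimum on the unit sphere. Hence there is $c\in(0,1)$ such that
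\begin{equation}\label{eq:general-position}
\#\{j\colon|\theta\cdot\xi_j|<c\}<m\qquad\text{for every unit vector }\theta.
\end{equation}
Put $\tau:=c\e/2$.

\emph{Step 2: an almost extremal set.}
Since $L=1$, there is $F\in C_c^\infty(N;\R^m)$ with $\|\nabla F\|_\infty\leq1$ such that the functional $\Lambda(\cdot,F)$ on $L_1(K)$ has norm greater than $1-\tau^2/2$. This functional is integration against some $h\in L_\infty(K)$. Replacing $F$ by $-F$ if necessary, we may assume that
\[
E:=\{x\in K\colon h(x)>1-\tau^2/2\}
\]
has positive measure. From now on $F$ and $E$ are fixed. For each measurable $A\subset E$ choose a measure $V_A=a_A|V_A|$ that represents $\one_A$ and satisfies $\|V_A\|\leq|A|$. As $|a_A|=1$ and $|\nabla F|\leq1$,
\[
\int|a_A-\nabla F|^2\,d|V_A|\leq2\|V_A\|-2\Lambda(\one_A,F)\leq2|A|-2(1-\tau^2/2)|A|=\tau^2|A|.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:aligned}
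\int|a_A-\nabla F|\,d|V_A|\leq\tau|A|.
\end{equation}

\emph{Step 3: local kernel directions.}
Because $\dim N<m$, the map $\nabla F(p)\colon\R^m\to T_pN$ annihilates some unit vector $\theta$, for each $p\in N$. This is the only use of the assumption on the dimension. By continuity, $|(\nabla F)\theta|\leq\tau$ near $p$. Cover $\supp F$ by finitely many such neighbourhoods, with unit vectors $\theta_1,\dots,\theta_r$. Take nonnegative $\chi_1,\dots,\chi_r\in C_c^\infty(N)$, supported in these neighbourhoods, whose sum is at most $1$ and equals $1$ on $\supp F$. Let $\chi_0=1-\sum_{k\geq1}\chi_k$ and let $\theta_0$ be any unit vector. Then $\sum_{k=0}^r\chi_k=1$ and $|(\nabla F)\theta_k|\leq\tau$ wherever $\chi_k\neq0$. Together with \eqref{eq:aligned} this gives
\begin{equation}\label{eq:kernel}
\sum_{k=0}^r\|\chi_kV_A\theta_k\|\leq\int\big(|a_A-\nabla F|+\tau\big)\,d|V_A|\leq2\tau|A|\qquad(A\subset E).
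\end{equation}
For $j\leq J$ put
\[
I_j:=\{k\colon|\theta_k\cdot\xi_j|\geq c\},\qquad\beta_j:=\sum_{k\notin I_j}\chi_k.
\]
By \eqref{eq:general-position} we have $\sum_{j=1}^J\beta_j\leq m$ on $N$.

\emph{Step 4: choice of the wave.}
Let $g_{j,n}$ be the functions of Lemma~\ref{lem:waves} for the set $E$ and the direction $\xi_j$. For each $n$, take a finite measurable partition $\mathcal A_n$ of $E$ such that all of $g_{1,n},\dots,g_{J,n}$ are constant on each $A\in\mathcal A_n$. Denote their values on $A$ by $g_{j,n}(A)$ and set
\[
V_{j,n}:=\sum_{A\in\mathcal A_n}g_{j,n}(A)V_A,\qquad w_n:=\frac1{|E|}\sum_{A\in\mathcal A_n}|V_A|.
\]
Then $V_{j,n}$ represents $g_{j,n}$. Since $|g_{j,n}(A)|\leq|E|^{-1}$, the bound $\|V_A\|\leq|A|$ and \eqref{eq:kernel} yield
\begin{equation}\label{eq:lifts}
|V_{j,n}|\leq w_n,\qquad w_n(N)\leq1,\qquad\sum_{k=0}^r\|\chi_kV_{j,n}\theta_k\|\leq2\tau.
\end{equation}
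The common partition ensures that $w_n$ does not depend on $j$. Thus $\sum_j\int\beta_j\,dw_n\leq m$, and for each $n$ there is an index $j$ with
\begin{equation}\label{eq:bad}
\int\beta_j\,dw_n\leq m/J\leq\e.
\end{equation}
Fix a $j$ for which \eqref{eq:bad} holds for infinitely many $n$, and keep only those $n$. By Lemma~\ref{lem:waves}(i), the sequence $\mu_n:=q(g_{j,n}\xi_j)$ is normalised and weakly null.

\emph{Step 5: the estimate.}
For $k\in I_j$ the vector
\[
\eta_k:=\xi_j-\frac{\theta_k}{\theta_k\cdot\xi_j}
\]
is orthogonal to $\xi_j$. Using the partition of unity, we write
\[
V_{j,n}\xi_j=\beta_jV_{j,n}\xi_j+\sum_{k\in I_j}\frac{\chi_kV_{j,n}\theta_k}{\theta_k\cdot\xi_j}+\sum_{k\in I_j}\chi_kV_{j,n}\eta_k.
\]
By \eqref{eq:lifts} and \eqref{eq:bad}, the first term on the right has norm at most $\e$ and the second has norm at most $2\tau/c=\e$. Since $U\mu_n=[V_{j,n}\xi_j]$ by \eqref{eq:represent}, we obtain
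\[
\|U\mu_n-z_n\|\leq2\e,\qquad\text{where }z_n:=\sum_{k\in I_j}[\chi_kV_{j,n}\eta_k].
\]
By \eqref{eq:represent} and Lemma~\ref{lem:waves}(ii), $[V_{j,n}\eta_k]=Uq(g_{j,n}\eta_k)$ tends to zero in norm for each $k\in I_j$. The measures $V_{j,n}\eta_k$ are bounded, and the finitely many $\chi_k$ and $\eta_k$ do not depend on $n$. So Lemma~\ref{lem:cutoff} allows us to pass to a subsequence along which $z_n$ converges in norm to some $z$. Now $z_n-U\mu_n$ converges weakly to $z$, hence $\|z\|\leq2\e$. Therefore $\limsup_n\|U\mu_n\|\leq4\e$ along this subsequence.
\end{proof}

\begin{corollary}\label{cor:no-embedding}
Let $K$ and $N$ be as in Proposition~\ref{prop:obstruction}.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $X$ has the Schur property, then $\F(K)$ is not isomorphic to a subspace of $\D(N)\oplus X$.
\item There is no bi-Lipschitz embedding of $\F(K)$ into $\D(N)$.
\end{enumerate}
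Both statements also hold with $\F(N)$ in place of $\D(N)$.
\end{corollary}

\begin{proof}
Let $(U,U')\colon\F(K)\to\D(N)\oplus X$ be a bounded operator. The sequences that Proposition~\ref{prop:obstruction} provides for $U$ are weakly null, so $\|U'\mu_n\|\to0$. Hence $(U,U')$ is not bounded below, which proves (i). As $\F(K)$ is separable and $\D(N)$ is a dual space, (ii) follows from (i) and the theorem of Heinrich and Mankiewicz. The last claim follows from Lemma~\ref{lem:F-in-D}.
\end{proof}

\subsection{Conclusion of the proof and consequences}\label{ssec:conclusion}
We can now state and prove the classification.

\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that the following holds for all model spaces $M$ and $N$, of finite or infinite dimension.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $\dim M=\dim N$, then $d_{BM}(\F(M),\F(N))\leq C$. Equivalently, there is a \wtow continuous isomorphism between $\Lip_0(M)$ and $\Lip_0(N)$ with distortion at most $C$.
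\item If $\dim M>\dim N$, then there is no bi-Lipschitz embedding of $\F(M)$ into $\F(N)$.
\end{enumerate}
In particular, $\F(M)\simeq\F(N)$ if and only if $\dim M=\dim N$.
\end{theorem}

\begin{proof}
Propositions~\ref{prop:Phi} and~\ref{prop:Euclidean} give
\[
\Lip_0(\H^d)\approx\ell_\infty(Z)\approx\Lip_0(\E^d)\approx\Lip_0(\Sph^d),
\]
and (i) follows by passing to the preduals. For (ii), let $d=\dim N$. If $d$ is finite, then $N$ is a manifold and $M$ contains a bi-Lipschitz copy of a closed ball of $\R^{d+1}$, so Corollary~\ref{cor:no-embedding} applies. If $d$ is infinite, then $\F(N)$ has density character $d$, whereas $\F(M)$ has the larger density character $\dim M$.
\end{proof}

The dimension can in fact be recovered from the free space of an arbitrary manifold.

\begin{corollary}\label{cor:manifolds}
Let $N$ be a manifold and let $m$ be a positive integer. Then $\F(\H^m)$ embeds into $\F(N)$, linearly or by a bi-Lipschitz map, if and only if $m\leq\dim N$. Hence manifolds with isomorphic free spaces have the same dimension.
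\end{corollary}

\begin{proof}
Let $K$ be the closed unit ball of $\R^m$. By Theorem~\ref{thm:main} and \cite[Corollary~3.5]{Kaufmann}, we have $\F(\H^m)\simeq\F(\R^m)\simeq\F(K)$. If $m\leq\dim N$, then $N$ contains a bi-Lipschitz copy of $K$. If $m>\dim N$, apply Corollary~\ref{cor:no-embedding}.
\end{proof}

Next we return to the decomposition \eqref{eq:BLR} and show that its Euclidean summand is unique.

\begin{corollary}
Let $m$ and $d$ be positive integers. If $\F(\H^m)\simeq\F(\R^d)\oplus\F(\mathcal N)$ for some uniformly discrete metric space $\mathcal N$, then $d=m$.
\end{corollary}

\begin{proof}
Since $\F(\mathcal N)$ has the Schur property, Corollary~\ref{cor:no-embedding}(i) gives $m\leq d$. Since $\F(\R^d)$ embeds into $\F(\H^m)$, Theorem~\ref{thm:main} gives $d\leq m$.
\end{proof}

Having worked with $\D(N)$, we also obtain a result on smooth functions. For $d=1$ it is due to G.M.~Henkin \cite{Henkin} and S.V.~Kislyakov \cite{Kislyakov}.

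\begin{corollary}
If $m>d\geq1$, then $C^1([0,1]^m)$ is not isomorphic to a quotient of $C^1([0,1]^d)$. In particular, the spaces $C^1([0,1]^d)$, $d=1,2,\dots$, are mutually non-isomorphic.
\end{corollary}

\begin{proof}
Let $N$ be the flat torus $\R^d/2\Z^d$. Restriction maps $C^1(N)$ onto $C^1([0,1]^d)$, and $C^1(N)^*\simeq\D(N)\oplus\R$. If the claim failed, $C^1([0,1]^m)^*$ would therefore embed into $\D(N)\oplus\R$. But $\F([0,1]^m)$ embeds into $C^1([0,1]^m)^*$, because every $1$-Lipschitz function on the cube is a uniform limit of smooth $1$-Lipschitz functions. This contradicts Corollary~\ref{cor:no-embedding}(i).
\end{proof}

\begin{remark}\label{rem:duals}
By duality, for $m>d$ there is no \wtow continuous operator from $\Lip_0(\R^d)$ onto $\Lip_0(\H^m)$. We do not know whether these spaces can be isomorphic without weak$^*$ continuity when $m>d\geq2$. This is a different question, as the isomorphism $\Lip_0(\Z^d)\simeq\Lip_0(\R^d)$ from \cite{CCD} shows. The proof of Proposition~\ref{prop:obstruction} does not answer it. There the frequency $n$ has to be large in terms of the modulus of continuity of $\nabla F$, over which we have no control, so the argument gives no uniform estimate on finite-dimensional subspaces.
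\end{remark}

\end{document}
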